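# Every almost contact manifold of dimension at least five has infinitely many Liouville fillable contact structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van Koert proved that a simply connected contact manifold with a nice, index-positive contact form carries infinitely many contact structures. We remove all of these hypotheses and strengthen the conclusion. On a closed connected manifold of dimension at least five, every homotopy class of almost contact structures contains infinitely many pairwise non-contactomorphic Liouville fillable, hence tight, contact structures. The main step is a Liouville substitute for handles above the middle dimension.

## 1. Introduction

Contact and almost contact structures are cooriented, and n ≥ 3 throughout. A *Liouville cobordism* from Y₋ to Y₊ is a compact manifold with boundary Y₋ ⊔ Y₊ and a 1-form λ such that dλ is symplectic and the Liouville field points in along Y₋ and out along Y₊. If Y₋ is empty, it is a *Liouville domain*, or a *Liouville filling* of Y₊.

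### Previous results

Van Koert [vK] showed that a simply connected contact manifold has infinitely many contact structures if it admits an index-positive contact form without Reeb orbits of degree −1, 0 or 1. These hypotheses force c₁ = 0. He asked whether they can be weakened. The strongest later results that I know are the following.

- Borman, Eliashberg and Murphy [BEM] showed that each almost contact class contains an overtwisted structure, unique up to isotopy. Any further structure in the class is tight.
- Bowden, Crowley and Stipsicz [BCS1, BCS2] determined which classes contain a Stein fillable structure. Their criterion fails for many exotic spheres, for certain classes on S^{8k−1} with k ≥ 2, and for all aspherical manifolds.
- Lazarev [L1] found infinitely many contact structures in every Stein fillable class with c₁ = 0.
- Bowden, Gironella, Moreno and Zhou [BGMZ] found further infinite families in Stein fillable classes with torsion c₁, in dimensions at least seven. They and Zhou [Z] also found a tight non-fillable structure in each class that already contains a tight one.
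- Avdek and Zhou [AZ] proved that Bourgeois' structures on products with T² are tight. For arbitrary manifolds, Ajij, Chakraborty and Sen [ACS] treat domination, with positive degree, by Liouville fillable manifolds.

To my knowledge, it was open whether every almost contact class contains even one tight structure.

### New results

**Main Theorem.** *Let (M,J) be a closed connected almost contact manifold of dimension 2n−1 ≥ 5. Then J is homotopic to infinitely many pairwise non-contactomorphic Liouville fillable contact structures.*

The dimension bound is sharp, since S³ has only one tight structure. The theorem follows from two results.

**Theorem A.** *Let (Y₀,ξ₀) be a closed contact manifold, possibly empty, and let (M,J) be a closed connected almost contact manifold, both of dimension 2n−1. There is a Liouville cobordism from (Y₀,ξ₀) to (M,ξ) for some contact structure ξ homotopic to J.*

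Write b(F) = dim H_*(F;ℤ/2).

**Theorem B.** *For every closed connected contact manifold (M^{2n−1},ξ) there is a constant c with the following property. If W^{2n} is a flexible Weinstein domain with boundary diffeomorphic to S^{2n−1}, then every Liouville filling F of (M,ξ) # ∂W satisfies b(F) ≥ bₙ(W) − c.*

*Proof of the Main Theorem.* Theorem A with Y₀ empty gives a Liouville fillable ξ homotopic to J. By [L1, Theorem 1.9] there are flexible domains W_j with bₙ(W_j) → ∞ whose boundaries are S^{2n−1} with its standard almost contact class. The structures (M,ξ) # ∂W_j are Liouville fillable and homotopic to J.

The minimum of b(F) over all Liouville fillings F is a contactomorphism invariant. It is finite for each j, and it tends to infinity with j by Theorem B. ∎

The same argument gives infinitely many Stein fillable structures in every Stein fillable class. This removes the assumption c₁ = 0 from Lazarev's result.

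### Sources of the ideas

The bordism framework is that of [BCS1]. The manifold N in §3 underlies the Liouville pairs of Massot, Niederkrüger and Wendl [MNW], which generalize examples of Mitsumatsu and Geiges. Thickening a foliation to a Liouville domain is familiar in dimension three from work of Mitsumatsu, Zung and Massoni. The hypersurface in Step 4 of §3 is a version of the Kauffman–Neumann knot product. It extends the known use of branched covers to enlarge neighbourhoods of contact submanifolds.

Summing with exotic contact spheres is the method of Ustilovsky and van Koert, and the flexible spheres are Lazarev's. The neck stretching in §5 follows [BO, CFO, CO, L1], but we impose no condition on the filling.

We write λ₀ = ½Σ(u dv − v du) for the standard Liouville form on any ℂ^d, and D^{2d}(R) for the closed ball of radius R.

## 2. Two known flexibility statements

For a closed stably complex manifold M^{2n−1}, let Ω(M) be the bordism group of closed (2n−1)-manifolds with a map to M covered by an isomorphism of stable real tangent bundles. Such manifolds, and bordisms between them, inherit stable complex structures from M.

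We use that the fibre of SO(2n)/U(n) → SO/U is (2n−2)-connected.

**Lemma 1** (Eliashberg; Bowden–Crowley–Stipsicz). *Let (Y,ξ) be a closed contact manifold and (M,J) a closed connected almost contact manifold, both of dimension 2n−1. Assume one of the following.*

*(a) There is a stably complex cobordism from Y to M built from handles of index at most n.*

*(b) There is a map Y → M, covered by an isomorphism of stable complex tangent bundles, with [Y] = [M] in Ω(M).*

*Then there is a Liouville cobordism from (Y,ξ) to a contact structure on M homotopic to J.*

*Proof.* We recall the argument of [BCS1]. In case (b), take a bordism Z over M. Surgery below the middle dimension makes Z → M n-connected, so (Z,M) is (n−1)-connected. Wall's theorem [W] then gives (a).

In case (a), the stable complex structure destabilizes relative to Y. Eliashberg's theorem [CE, Theorem 13.1] makes the cobordism Weinstein. The resulting structure on M is stably homotopic to J, so it differs from J by connected sum with a stably standard almost contact sphere. Such spheres are Stein fillable by [BCS1]. ∎

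**Lemma 2.** *Let J be an almost contact structure on Y^{2n−1}. Suppose J is a contact structure near a contact submanifold S of codimension at least two, where S is closed or open. Let K ⊂ S be compact. Then every contact structure ξ homotopic to J is isotopic to one that equals J near K and is homotopic to J relative to a neighbourhood of K.*

*Proof.* Cover the homotopy from J to ξ by automorphisms F_s of TY with F₀ = id. Their restrictions to TS make the inclusion of S a formal isocontact embedding into (Y,ξ). It is homotopic, through formal isocontact embeddings, to a genuine one. For open S, or in codimension at least four, this is Gromov's theorem [EM, 12.3.1]. For closed S of codimension two it is the theorem of Casals, Pancholi and Presas [CPP, Theorem 2].

Near K, extend the isotopy of embeddings to an ambient isotopy φ_t. Extend the formal data to isomorphisms F_{t,s} defined on TY|_S, with F_{t,0} = dφ_t and with F_{t,1} carrying J to ξ. By uniqueness of tubular neighbourhoods and the contact neighbourhood theorem, we can arrange that φ₁ is a contactomorphism near K and that F_{1,s} is independent of s.

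Along S near K, the family F_{t,s}^*ξ contracts the loop of structures running from J through ξ to φ₁^*ξ. Homotopy extension now gives the relative homotopy. ∎

## 3. Liouville domains with wide discs

The next proposition is the geometric core of the paper. The essential point is that ε can be arbitrarily small.

**Proposition 3.** *Let d ≥ 2 and ε > 0. There is a Liouville domain (V^{2d+2},λ) containing B = D^{2d}(2) × D²(ε) such that:*

1. *λ = λ₀ on B, and B ∩ ∂V = D^{2d}(2) × ∂D²(ε);*
2. *the projection B ∩ ∂V → ∂D²(ε) extends continuously to ∂V;*
3. *TV is stably trivial as a complex bundle.*

### Step 1. A four-dimensional model

Give T\*ℝ² the coordinates (y,η) and the form λ_X = η·dy. We construct a domain

X = {|η| ≤ ϱ(y, η/|η|)}, with |ϱ − 1| < 1/100,

and a function g = g₁ + ig₂ : X → ℂ with the following properties.

- **(X1)** ϱ = 1 and g = 1 when |y| is large.
- **(X2)** Along g⁻¹(0), we have dg₁∧dg₂∧dλ_X > 0 on X and dg₁∧dg₂∧λ_X > 0 on ∂X.
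- **(X3)** X contains a polydisc D²(a) × D²(b), with coordinates (z,w), which meets ∂X in {|w| = b}. On the polydisc, g = z and λ_X = λ₀ + dφ, where φ vanishes near {|w| = b}. The map η/|η| has degree ±1 on the circle {z = 0, |w| = b}.

Identify ℝ² with ℂ and write η = re^{iθ}. Choose a nondecreasing function κ(r) ≤ 1 which equals r near 0 and is constant for r ≥ ½. Consider the disjoint discs

Π_± = {y = ±(2 + iκ(r)e^{iθ}), r ≤ 1}.

On them λ_X = ∓rκ(r)dθ. So both discs are symplectic, and they are cylindrical near their boundaries, which are positively transverse knots. Their symplectic orientations project to opposite orientations of the η-plane. It follows that either the function

$$\bigl(y-2-i\kappa e^{i\theta}\bigr)\,\overline{\bigl(y+2+i\kappa e^{i\theta}\bigr)}$$

or its conjugate satisfies (X2). Call this function g. It has winding number zero for large |y|, so we can make it equal to 1 there without creating zeros.

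Let πb² be the area of Π₊. The contact neighbourhood theorem identifies a neighbourhood of ∂Π₊ in {|η| = 1} with a neighbourhood of {0} × ∂D²(b) in ℂ × ∂D²(b). Use the normal framing that extends over Π₊, and match the two contact forms along the knot. Then λ₀ pulls back to ϱλ_X, with ϱ = 1 on the knot. Cut ϱ off to 1 in a small neighbourhood of the knot. This defines X.

The Liouville flows extend the identification to a collar of ∂X near the knot. The relative symplectic neighbourhood theorem extends it along Π₊. The functions g and z coorient this disc in the same way, so we may deform g to equal z near it. For small a this gives (X3).

Put R = 4b/ε, fix an integer k ≥ 2 with ka² > R², and set

f(x) = x₁^k + … + x_d^k, x ∈ ℂ^d.

Rescaling y multiplies a, b and R by a common factor. We can therefore make R as small as we like later on, without changing k.

### Step 2. A foliated manifold with a divisor

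Let 𝕂 be a totally real number field with embeddings σ₀,…,σ_d. Let Γ be the semidirect product of its ring of integers with its group of totally positive units. An integer c and a unit u act on ℍ^d × ℝ by

ζ_j ↦ σ_j(u)ζ_j + σ_j(c), t ↦ σ₀(u)t + σ₀(c).

By Dirichlet's unit theorem, the quotient N is a closed manifold, namely a T^{d+1}-bundle over T^d. It is foliated by the complex leaves t = const. Put

ψ = −Σ log Im ζ_j.

This function is strictly plurisubharmonic on leaves. The units have norm one, so the form e^{−ψ}dt descends to N, as does the leafwise differential of ψ. The invariant fields (Im ζ_j)∂/∂ζ_j trivialize the tangent bundle of the foliation.

The canonical bundle Λ of the leaves is therefore topologically trivial, and the Poincaré metric gives it positive curvature along the leaves. (It is also the complexified normal bundle of the foliation. Since N lies in (ℍ^d × ℂ)/Γ, this is at odds with the statement of [Br] for arbitrary non-Kähler ambient manifolds. The explicit formulas above verify everything we use.)

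The theorem of Ohsawa and Sibony [OS] says that a compact Levi-flat CR manifold with a positive CR line bundle embeds in projective space by CR sections of a power of that bundle, with any prescribed finite regularity. Fix a large regularity. We work in this finite differentiability class until the end of Step 6.

We obtain a finite-dimensional space of leafwise holomorphic sections of some Λ^ν which realizes every leafwise holomorphic 1-jet at every point. In this space choose s₀ and s = (s₁,…,s_d) so that:

- the set {s = 0} is nonempty, and along it s₀ ≠ 0 and the leafwise derivative of s is invertible;
- wherever f(s) = 0 and s ≠ 0, the leafwise derivative of f(s) is nonzero.

Such a choice exists. Each excluded set of 1-jets has complex codimension d+1, while dim_ℝ N = 2d+1, so a generic choice avoids them. Having a nondegenerate zero of s is a nonempty open condition.

For all small τ > 0, the set

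N_τ = {f(s) = τs₀^k}

is cut out transversely on every leaf. Near {s = 0} this holds because the x_j = s_j/s₀ are leafwise coordinates and 0 is the only critical value of f. Elsewhere it follows from the second condition and compactness.

### Step 3. Forms that are standard in a chart

Near a zero of s, use the foliated chart (x,t). We first change ψ inside this chart.

Take a cutoff χ₀(x) equal to 1 near 0, a small δ > 0 and a large constant A. The regularized maximum of ψ + δχ₀ log|x|² and |x|² − A is strictly plurisubharmonic on leaves. It equals |x|² − A near x = 0, and it equals ψ outside the support of χ₀. Interpolate linearly between it and ψ using a cutoff in t, and call the result ψ again.

Let β be a 1-form on N whose restriction to the leaves is −¼ dψ∘i. Choose it to equal λ₀(x) near the centre of the chart.

Next define α = e^{−u}dt. Here u = ψ, except in the region where ψ = |x|² − A. In that region take u to be a function of (|x|²,t) which is nondecreasing in |x|² and constant near the centre. Then

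dα = −h dψ∧α, with h ≥ 0. (1)

Let y₁ be a suitable constant multiple of t, centred at the chosen point. For some ρ > 0 we have

β = λ₀(x) and α = dy₁ on {|x| ≤ ρ, |y₁| ≤ ρ}.

Let y₂ be the coordinate on S¹. On N × S¹ × ℝ² put

λ = β + η₁α + η₂dy₂.

The form dλ is symplectic, since dβ is symplectic on leaves. In the chart, λ = λ₀(x) + λ_X.

The symplectic tangent bundle of N × S¹ × ℝ² is trivial. Indeed, the tangent bundle of the foliation is a trivial symplectic subbundle, and its symplectic complement contains the trivial Lagrangian subbundle spanned by ∂/∂η₁ and ∂/∂η₂.

Now rescale X so that R < ρ/3.

### Step 4. The local hypersurface

Let χ₁(x) be a cutoff equal to 1 for |x| ≤ ρ/3 and to 0 near and beyond |x| = 2ρ/3. On D^{2d}(2ρ/3) × X put

σ = f − τ(1 + χ₁(g − 1)), E = σ⁻¹(0).

**Claim.** *For small τ > 0, E is a symplectic submanifold, and its Liouville field points out along the part of its boundary lying over ∂X.*

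It suffices to show that, along σ = 0, the two forms

d Re σ ∧ d Im σ ∧ (dλ)^{d+1} on D^{2d} × X,

d Re σ ∧ d Im σ ∧ λ ∧ (dλ)^d on D^{2d} × ∂X

are positive. Let q denote either form divided by a fixed positive product volume form. Where |y| is large we have σ = f − τ and there is nothing to prove, so we work over a compact set.

For |x| ≥ ρ/3 we have q = c|df|² + O(τ) with c > 0. This is positive for small τ.

For |x| ≤ ρ/3 we have σ = f − τg. Expanding by bidegree gives

q = c|df|² + τ²j + O(τ|x||df|). (2)

Here j is a function on X or ∂X, and it is positive along g = 0 by (X2). The mixed term occurs only in the second form. It comes from λ₀∧(dλ₀)^{d−1}∧dλ_X, which accounts for the factor |x|.

Suppose that q ≤ 0 at points of E for a sequence τ → 0. Then (2) gives |df| = O(τ), so x → 0. Euler's identity gives k|f| ≤ |x||df| = o(τ), so g = f/τ → 0. Hence j is eventually bounded below by some j₀ > 0. Now (2) gives q ≥ τ²(j₀ − o(1)) > 0, a contradiction. This proves the claim.

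Fix τ small enough for the claim and for Step 2.

### Step 5. Closing up

We show that

V′ = N_τ × S¹ × {|η| ≤ C}

is a Liouville domain for large C. On V′,

(dλ)^{d+1} = d(d+1) dη₁∧α∧dη₂∧dy₂∧(dβ)^{d−1} ≠ 0.

With η = Ce^{iθ}, the boundary orientation is given by

vol = −dθ∧α∧dy₂∧(dβ)^{d−1}.

Let Z be the Liouville field of β on the leaves of N_τ. These leaves are complex, so Z is a positive multiple of the gradient of ψ, and dψ(Z) ≥ 0. On the leaves,

(d−1) dψ∧β∧(dβ)^{d−2} = dψ(Z)(dβ)^{d−1}.

Using this identity and (1), we find on ∂V′

λ∧(dλ)^d = d·C²(1 + h cos²θ · dψ(Z)) vol + O(C).

No higher power of C occurs, because every factor C comes with a factor α or dy₂. The expression is positive for large C, as required.

Now apply the map (y,η) ↦ (y/C, Cη), which preserves λ_X, to X and g. For large C, the part of X where ϱ ≠ 1 or g ≠ 1 lies over our chart. Define V by changing V′ over the chart as follows.

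- For |x| ≤ 2ρ/3, use E.
- For 2ρ/3 ≤ |x| ≤ ρ, use {f = τ, |η| ≤ C(1 + χ₂(x)(ϱ − 1))}. Here χ₂ is a cutoff decreasing from 1 to 0, with |dχ₂| ≤ 4/ρ.

In the second region the Liouville field is η·∂_η + Z, where Z is the orthogonal projection of x/2 to the tangent space of {f = τ}. Thus |dχ₂(Z)| ≤ 2. Since |ϱ − 1| < 1/100, the field points outward. So V is a Liouville domain.

The domain V is a symplectic submanifold of N × S¹ × ℝ², cut out by a section of the topologically trivial line bundle Λ^{νk}. By Step 3, this proves property 3.

### Step 6. The wide disc

By (X3), V contains

{x : |x| < ρ/3, |f(x)| < τa} × D²(b),

embedded by z = f(x)/τ. On this set λ = λ₁(x) + λ₀(w) + dφ, where we put

λ_s = λ₀ + s(f/τ)^*λ₀, 0 ≤ s ≤ 1.

The forms dλ_s are Kähler on ℂ^d. The forms λ_s are invariant under scalar rotation, whose generator we call v. Put

μ_s = 2λ_s(v) = |x|² + sk|f|²/τ².

The Moser field v_s, defined by ι_{v_s}dλ_s = −∂_sλ_s, satisfies ∂_sμ_s + dμ_s(v_s) = 0. Its flow therefore exists for 0 ≤ s ≤ 1, and it maps D^{2d}(R) symplectically onto {μ₁ ≤ R²}. On the latter set, |x| ≤ R < ρ/3 and |f|²/τ² ≤ R²/k < a².

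We obtain a symplectic embedding of D^{2d}(R) × D²(b) into V which meets ∂V exactly in {|w| = b}. On it, λ = λ₀ + d(φ′ + φ), where φ′ depends only on the first factor.

Subtract d(χ₃(φ′ + φ)) from λ, where χ₃ is a cutoff on the first factor equal to 1 near D^{2d}(R/2). On the affected part of ∂V, the new form is the sum of ½b² d(arg w) and a primitive of the symplectic form of the first factor. It is therefore still a positive contact form.

After multiplying λ by (ε/b)², the set D^{2d}(R/2) × D²(b) becomes the required B. This proves property 1.

The map η/|η| is defined on all of ∂V. By (X3) it has degree ±1 on the circle factor of B ∩ ∂V. Homotopy extension gives property 2.

Finally, all data near B are C^∞ in the chart coordinates. By Whitney's theorem, this smooth structure near B extends to a compatible smooth structure on V. Approximate λ in C¹ by a smooth form, keeping it fixed near B. The Liouville conditions are C¹-open, so Proposition 3 is proved. ∎

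## 4. Proof of Theorem A

Adding a standard ball and Weinstein 1-handles, we may assume that Y₀ is nonempty and connected. Call a closed connected stably complex manifold Y *reachable* if there is a Liouville cobordism from (Y₀,ξ₀) to a contact structure on Y inducing its stable complex structure. By Lemma 1(a), this contact structure can then be chosen in any almost contact class inducing that stable structure. We must show that M is reachable.

Fix d ≥ 2. Let L be one of the Liouville domains

D^{2(n−d−1)} (for d ≤ n−1), D\*S¹ × D^{2(n−d−2)} (for d ≤ n−2).

Put Q = D² × L. Then D^{2d} × Q, attached along S^{2d−1} × Q, is a 2n-dimensional handle of index 2d in the first case, and a round handle of index 2d in the second.

**Lemma 4.** *Suppose a stably complex cobordism from Y to Y₊ consists of one such handle. If Y is reachable, so is Y₊.*

*Proof.* **Standardizing the attaching region.** Write S^{2d} = ℂ^d ∪ {∞} and D′ = S^{2d} ∖ int D^{2d}(1). Identify the handle with D′ × Q. Take the bounding stable framing of S^{2d}, homotoped to be standard on D^{2d}(2). Its product with a complex framing of Q is a stable framing Θ of S^{2d} × Q.

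After a reflection of Q if necessary, Θ gives the correct orientation on the handle. The handle is homotopy equivalent to a point or a circle, and SO/U is simply connected. We may therefore assume that its stable complex structure is the one defined by Θ.

On S^{2d−1} × Q, this structure is the stabilization of ker(λ₀ + λ_L). Destabilize over Y relative to this region. We obtain an almost contact structure J₀ on Y which is standard on the region. Choose a Liouville cobordism from Y₀ to (Y,ξ) with ξ homotopic to J₀.

Apply Lemma 2 with K = S = S^{2d−1} in the first case, and with K = S^{2d−1} × S¹ ⊂ S = S^{2d−1} × int D\*S¹ in the second. Then shrink the handle. We may now assume that Q = D²(ε) × L for some ε > 0 and a scaled-down L, that ξ is standard near S^{2d−1} × Q, and that ξ is homotopic to J₀ relative to this region. Rescaling the cobordism and moving Y in its completion, we may also assume that the contact form there is λ₀ + λ_L.

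**The Liouville handle.** Take V from Proposition 3 for this ε. Attach

(V ∖ (int D^{2d}(1) × D²(ε))) × L

to the cobordism along S^{2d−1} × Q. The Liouville field enters the new piece through this face, and the two Liouville forms match on collars. The field points out of all other faces. Rounding corners gives a Liouville cobordism from Y₀ to

Y′ = (Y ∖ (S^{2d−1} × int Q)) ∪ P,

where

P = ∂(V × L) ∖ (int D^{2d}(1) × ∂Q).

The manifold Y₊ has the same description, with D′ × ∂Q in place of P.

**Comparing Y′ with Y₊.** By property 2, the projection B → D²(ε) extends to a map of pairs (V,∂V) → (D²(ε),∂D²(ε)). Its product with the identity of L restricts to a map

p : ∂(V × L) → ∂Q,

which is the projection on D^{2d}(2) × ∂Q. Since D′ is contractible, there is a map P → D′ × ∂Q with second component p which is the identity on the boundary. It extends by the identity to a map Y′ → Y₊.

By property 3, V × L has a stable complex framing equal to Θ on B × L. Matching this framing with Θ covers Y′ → Y₊ by an isomorphism of stable complex tangent bundles.

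The inclusion of ∂Q ≃ D′ × ∂Q, together with Θ, defines a homomorphism

ι : Ω^{fr}_{2n−1}(∂Q) → Ω(Y₊).

Cutting and pasting gives

[Y′] − [Y₊] = ι[P ∪ −(D′ × ∂Q)] = ι([∂(V × L), p] − [S^{2d} × ∂Q]).

The last class vanishes, because the framing of S^{2d} bounds.

We have dim ∂Q = 2n−2d−1 < 2n−1. By Serre's finiteness theorem, Ω^{fr}_{2n−1}(∂Q) is therefore finite. Let m be its order. Then

[Y₊] = [Y′] + (m−1) ι[∂(V × L), p].

So the disjoint union of Y′ with m−1 copies of ∂(V × L) satisfies the hypothesis of Lemma 1(b) over Y₊. Since V × L is a Liouville domain, this union is the top of a Liouville cobordism from Y₀. Hence Y₊ is reachable. ∎

We can now prove Theorem A. Odd-dimensional complex bordism groups vanish, so there is a stably complex cobordism from Y₀ to M. By surgery we make it connected and simply connected. Handle cancellation and handle trading then give a decomposition whose indices lie between 1 and 2n−2. All intermediate levels are connected.

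Consider one handle, of index i, leading from a reachable level Y to the next level Y₊.

- If i ≤ n, then Y₊ is reachable by Lemma 1(a).
- If i = 2d > n, then Y₊ is reachable by Lemma 4.
- If i = 2d+1 > n, then 2 ≤ d ≤ n−2. Attach in addition a trivial 2d-handle, in a ball disjoint from the given attaching region. Asimov's fundamental lemma [As] says that two handles of consecutive indices, attached independently to the same boundary component, form one round handle. Lemma 4 shows that Y₊ # (S^{2d} × S^{2n−2d−1}) is reachable. Here the trace of the trivial handle embeds in Y₊ × ℝ, and we give it the induced stable complex structure. This trace is a bordism over Y₊, so Y₊ is reachable by Lemma 1(b).

By induction, M is reachable. ∎

## 5. Proof of Theorem B

We use ℤ/2 coefficients and write μ for the Conley–Zehnder index. The domain W is (n−1)-connected. After a Weinstein homotopy it consists of a ball and flexible n-handles [CE]. We need four published facts.

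**(F1)** The symplectic homology of W vanishes [BEE, MS].

**(F2)** There are contact forms α₁ ≥ α₂ ≥ … on ∂W and numbers D_i → ∞ such that all closed Reeb orbits of α_i with period at most D_i are nondegenerate and have μ ≥ 1.

This is what the proof of the flexible surgery theorem in [L1] gives, although its conclusion is recorded there as μ + n − 3 > 0. The new orbits correspond to cyclic words of Reeb chords, μ is the sum of the chord degrees, and Lazarev makes all these degrees positive. Old orbits keep their indices.

**(F3)** Any two contact structures in the same almost contact class admit smoothly trivial Weinstein cobordisms to a common contact structure [L2].

**(F4)** Given a period bound, attaching a sufficiently thin Weinstein 1-handle at generic points leaves the contact form unchanged near the closed orbits below that bound. The new orbits below the bound can be taken nondegenerate, with μ ≥ n. This is due to Ustilovsky, Yau and Cieliebak; see [C, L1].

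**Proposition 5.** *Let Σ be the boundary of a Weinstein domain U diffeomorphic to D^{2n}. Every Liouville filling F of Σ # ∂W satisfies b(F) ≥ bₙ(W) − 1.*

*Proof of Theorem B from Proposition 5.* Theorem A gives a Liouville cobordism from (M,ξ) to a sphere in the standard almost contact class. Apply (F3) to this sphere and the standard one. We obtain a Liouville cobordism Z from (M,ξ) to a sphere Σ as in Proposition 5. It does not depend on W.

Some Liouville trajectory runs from M to Σ, because the flow out of M is injective and expands volume. A neighbourhood of this trajectory is a piece of the symplectization of a Darboux ball. Replace that ball by its connected sum with ∂W. The result is a Liouville cobordism from M # ∂W to Σ # ∂W, diffeomorphic to Z.

If F fills M # ∂W, Proposition 5 gives

bₙ(W) − 1 ≤ b(F ∪ Z) ≤ b(F) + dim H_*(Z,M). ∎

### Proof of Proposition 5

Let r be the radial coordinate on the completion of a Liouville domain F. Write HF(F;a) for the Floer homology of a Hamiltonian of slope a at infinity. The action is 𝒜 = ∫λ − ∫H dt, and the differential decreases it. For small e > 0,

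HF(F;e) = H^*(F), HF(F;−e) = H^*(F,∂F).

The continuation map HF(F;−a) → HF(F;−e) is dual to HF(F;e) → HF(F;a). When the groups are ℤ-graded, Floer degree j corresponds to cohomological degree n−j. For a general filling they are not ℤ-graded.

**Step 1. A model filling.** By (F1), there is T such that H^*(W) → HF(W;T) vanishes for the form α₁. By continuation, it also vanishes for every α_i. Choose i with D_i > 10T. Scale U so that Σ has no closed orbit of period at most 10T. Join U and W by a thin 1-handle to obtain a filling F₀ of

Y = Σ # ∂W.

By (F2) and (F4), all closed orbits on Y of period at most 10T are nondegenerate and have μ ≥ 1. Increase T slightly so that T and 4T are not periods. The Floer groups of F₀ are ℤ-graded, and Hⁿ(F₀) = Hⁿ(W).

We claim that

Hⁿ(F₀) → HF₀(F₀;T) is zero. (3)

Viterbo's transfer map Φ from F₀ to U ⊔ W is a monotone continuation map to a stair-shaped Hamiltonian, followed by projection onto the orbits of the subdomain [V]. The two boundaries coincide near the Reeb orbits of ∂W of period less than T. We can therefore choose the two Hamiltonians to agree near the corresponding Hamiltonian orbits.

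For such an orbit x, the constant cylinder is regular, and every other continuation cylinder starting at x strictly lowers action. So Φ(x) = x + (terms of lower action). By induction on action, Φ is onto the slope-T complex of U ⊔ W modulo constant orbits. On constant orbits it induces restriction in cohomology.

Let u ∈ Hⁿ(F₀). Its restriction is represented by ∂x for some chain x of degree one in that slope-T complex. Lift x, modulo constant orbits, to a chain x′ of degree one for F₀. There are no nonconstant orbits of degree zero, so ∂x′ is a Morse cocycle. Its class has the same restriction as u, and therefore equals u. This proves (3).

**Step 2. An action window.** Let F be any Liouville filling of Y, normalized to induce the chosen contact form. Take a Hamiltonian H on its completion with the following shape:

- it is constant, with value close to 2T, on r ≤ ½, including the interior of F;
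- it bends down just after r = ½ and has slope −4T until just before r = 1;
- it is convex near r = 1, with minimum 0;
- it has slope T afterwards.

The orbits in the interior and near r = ½ have action at most −2T + o(1). So all orbits of action greater than −T lie near r = 1. Perturb these in the usual way, independently of F, using a Morse function with two critical points on the sphere Y.

Let C be the Floer complex in the action window (−T,∞). Let C₋ be its subcomplex of action less than −e, and put C₊ = C/C₋. The generators have integer degrees, computed in the symplectization of Y:

- C₋ is generated by Reeb orbits γ traversed backwards, with degrees −μ(γ) and 1 − μ(γ). These are all at most 0.
- C₊ is generated by Reeb orbits traversed forwards, with degrees μ(γ) and μ(γ) + 1, and by two constant orbits, of degrees n and 1 − n. Exactly one of these generators has degree less than 1.

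For a = e and a = T, the part of the full Floer complex with action less than −a computes HF(F;−a). To see this, continue H linearly from the point of its convex part where the slope is −a, and apply the maximum principle; compare [CFO, §2].

Consequently, the connecting map δ_F : H(C₊) → H(C₋) factors as

H(C₊) → HF(F;−e) → H(C₋). (4)

The image of the first arrow is the kernel of HF(F;−e) → HF(F;T). The kernel of the second is the image of HF(F;−T). In particular,

rank δ_F ≤ b(F). (5)

For F = F₀, statement (3) makes the first arrow of (4) onto HF₀(F₀;−e). The dual of (3) makes the second arrow injective on this group, which has dimension bₙ(W). Let

Δ : (C₊)₁ → (C₋)₀

be the component of the differential between the indicated degrees. For F₀ we conclude that

rank Δ ≥ bₙ(W). (6)

**Step 3. Stretching the neck.** We show that, for suitable almost complex structures:

(i) the differential of C strictly lowers degree, for every F;

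(ii) the component that lowers degree by exactly one is the same for F and F₀.

Fix a generic almost complex structure on the symplectization of Y which is cylindrical and time-independent for r ≤ ½. Use it on longer and longer necks in F, as in [BO, §5] and [CO, §9.5].

A Floer cylinder u between generators x and y of C has energy at most 2T. It is holomorphic over r ≤ ½. By Stokes' theorem, the total integral of the contact form over u⁻¹{r = r₀} is at most 4T, for every regular value r₀ ≤ ½.

For r₀ ≤ 1/10, no component of this preimage is essential in the cylinder. Otherwise the energy between that component and the output y would be at most

4Tr₀ − (2T − o(1)) − 𝒜(y) < 0.

By SFT compactness, any sequence of cylinders from x to y in longer and longer necks therefore has a subsequential limit whose top level is a broken Floer cylinder from x to y in the symplectization of Y. It may have negative punctures, at Reeb orbits of period at most 4T. The breaking orbits lie in the action window, so they are generators of C.

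A piece from x′ to y′ with punctures at orbits γ_j has index

|x′| − |y′| − Σ_j (μ(γ_j) + n − 3).

Each piece has Hamiltonian ends and is regular for the generic structure. Translation invariance forces the index of each nontrivial piece to be at least one. Since μ(γ_j) + n − 3 ≥ 1, we get |x| − |y| ≥ 1, with equality only when there is no breaking and no puncture. No regularity or index information about the lower levels is used.

There are finitely many pairs x, y. Hence (i) holds for a sufficiently long neck. When |x| − |y| = 1, the cylinders counted are exactly the unpunctured cylinders in the symplectization of Y. This gives (ii).

**Step 4. The estimate.** By (ii), inequality (6) also holds for F.

Only one generator of C₊ has degree less than one. By (i), the cycles of C₊ in (C₊)₁ therefore form a subspace of codimension at most one.

All generators of C₋ have degree at most zero. By (i), every boundary in C₋ has zero component in degree zero. Projection to (C₋)₀ is thus well defined on H(C₋).

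On the cycles in (C₊)₁, the map δ_F followed by this projection is Δ. Combining this with (5) and (6) gives

b(F) ≥ rank δ_F ≥ rank Δ − 1 ≥ bₙ(W) − 1. ∎

This completes the proofs of Proposition 5, Theorem B and the Main Theorem.
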